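# Cascade Rates of Two-Dimensional Magnetohydrodynamic Turbulence in a Strong Mean Magnetic Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** From the cascade rates in two-dimensional simulations, Verma and Dar inferred that a Kolmogorov-like phenomenology holds even when the mean field $B_0$ is strong. We solve the strong-field limit of this problem without a closure. For all real-analytic periodic data, generic smooth data, and every $\eta>0$, the ideal solution stays smooth up to time $B_0^{1-\eta}$ when $B_0$ is large. Apart from the loss $\eta$, this is Kraichnan's cascade time. Throughout this interval each Elsässer field is passively sheared by the other. The limiting cascade rates are independent of $B_0$, and their peak values have exactly the Kolmogorov-like amplitude dependence, at any imbalance. Nevertheless, current and vorticity grow at most linearly, and there is no anomalous dissipation.

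## 1. Introduction

A mean magnetic field separates counter-propagating Alfvén waves. Whether this delays the turbulent cascade is the issue between the Kraichnan and Kolmogorov-like theories of magnetohydrodynamic (MHD) turbulence. Their spectral exponents are hard to distinguish numerically, so Verma and Dar [1] compared cascade rates instead, in decaying two-dimensional flows. The rates favoured the Kolmogorov-like theory at small cross helicity. Large cross helicity was left open.

Here we treat the same initial value problem rigorously for large $B_0$. We find that the cascade rates do take the Kolmogorov-like form, but that no Kolmogorov cascade accompanies them.

Section 2 reviews earlier work. Section 3 states the theorem, and Section 4 derives the cascade rates from it. Sections 5–7 contain the proof, and Section 8 the conclusions.

## 2. MHD Turbulence in a Mean Field

We work in a $2\pi$-periodic square with mean field $B_0e_1$. The ideal equations for $z^\pm=u\pm b$ are

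$$(\partial_t\mp B_0\partial_x+z^\mp\cdot\nabla)z^\pm=-\nabla p,\qquad \nabla\cdot z^\pm=0.\tag{1}$$

The Kraichnan-type theory [2] and the Kolmogorov-like theory [3] predict, respectively,

$$\Pi^+\approx\Pi^-\approx k(z_k^+z_k^-)^2/B_0,\qquad\qquad \Pi^\pm\approx k(z_k^\pm)^2z_k^\mp .\tag{2}$$

For fluctuations of order one, the first gives a cascade time of order $B_0$, and the second a time of order one. Later anisotropic theories [4] are also phenomenological.

Shebalin et al. [5] observed that every resonant triad contains a mode with $k_x=0$. The closest work to ours is that of Tronko, Nazarenko and Galtier [6]. In their formal two-dimensional kinetic equation these modes are frozen, the evolution is linear, and there is no local power-law cascade. Simulations also show that a strong field slows the formation of small scales [7].

Rigorous results are more limited. Localized waves in the whole space exist globally because they separate [8], which they cannot do in a periodic box. There, averaging theory [9] gives the limit $B_0\to\infty$ on fixed time intervals. Extended lifespans are known for weak magnetic fields and for small perturbations of Couette flow [10]. Phase mixing has been established for the linearized equations [11]. Non-conservative three-dimensional weak solutions exist at every Hölder exponent below $1/3$ [12], but these do not describe the evolution of given smooth data. None of these results follows (1), for general periodic data, up to a time that is a power of $B_0$.

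## 3. The Strong-Field Limit

Fix smooth, solenoidal data $z_0^\pm$ of zero mean and arbitrary size. A bar denotes the average over $x$. Define the shears

$$U^\pm(y)=\overline{z^\pm_{0,1}}(y).$$

We assume:

**(F)** Each of $U^\pm$ either vanishes identically or has only critical points of finite order.

This holds for all real-analytic data, including the band-limited data used in [1]. It also holds for an open dense set of smooth data.

Let $P$ be the projection onto solenoidal fields. The operators $S_U(t)=\exp(-tPU\partial_x)$ form a unitary group on solenoidal $L^2$ fields. Put $\zeta^\pm=S_{U^\mp}(t)z_0^\pm$, so that

$$\partial_t\zeta^\pm+P(U^\mp\partial_x\zeta^\pm)=0.\tag{3}$$

**Theorem.** *Assume (F), and let $0<\eta<1$. There is $B_*=B_*(z_0^\pm,\eta)$ such that, for $B_0\ge B_*$, the solution of (1) is smooth for $0\le t\le B_0^{1-\eta}$. On this interval,*

$$\sup_{x,y}\left|z^\pm(t,x,y)-\zeta^\pm(t,x\pm B_0t,y)\right|\le B_0^{-\eta/5},\tag{4}$$

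$$\|\partial_xz^\pm\|_\infty\le B_0^\eta,\qquad \|\partial_yz^\pm\|_\infty\le B_0^\eta(1+t).\tag{5}$$

The resonant term in (3) cannot be removed by a normal form, and it makes gradients grow. The usual energy estimates are exponential in $\int\|\nabla z\|_\infty dt$, so they fail long before these times. Our main estimates use no derivatives across the field lines.

## 4. Cascade Rates

Let $\mathcal E^\pm(K,t)$ be the energy of $z^\pm$ at wavenumbers above $K$. The cascade rate is $\Pi^\pm=\partial_t\mathcal E^\pm$. Let $\mathcal E_\infty^\pm$ and $\Pi_\infty^\pm$ be the same quantities for $\zeta^\pm$. The theorem has four consequences.

**(a) The rates have a limit independent of $B_0$.** Translation does not change a spectrum. Hence (4) gives $\mathcal E^\pm-\mathcal E^\pm_\infty=O(B_0^{-\eta/5})$, uniformly in $K$ and in $t\le B_0^{1-\eta}$. In particular, averages of $\Pi^\pm$ over fixed time intervals converge to those of $\Pi_\infty^\pm$.

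**(b) All the wave energy leaves the large scales.** If $U^\mp\not\equiv0$, the energy of $\zeta^\pm$ in the modes with $k_x\neq0$ and $|\mathbf k|\le K$ has long-time average zero.

By Wiener's theorem on continuous spectral measures, it suffices to show that $PU$ has no eigenfunction $e^{ikx}(\varphi',-ik\varphi)$ with $k\ne0$, where $U=U^\mp$. For a real eigenvalue $c$ we would have $\varphi\in H^1$ and

$$(U-c)\varphi'+p=0,\qquad k^2(U-c)\varphi+p'=0.$$

Thus $p$ is continuous, and $\varphi'\in L^2$ forces $p=0$ at each of the finitely many zeros of $U-c$. Also

$$(p\varphi^*)'=-(U-c)(|\varphi'|^2+k^2|\varphi|^2).$$

Integrating between consecutive zeros, or around the circle if there are none, gives $\varphi=0$.

**(c) The Kolmogorov-like amplitude law is exact.** Write $z_0^\pm=a_\pm f^\pm$ with $a_\pm>0$, and let $E^\pm$ be the total energies. Equation (3) gives

$$\Pi^\pm_\infty(K,t)=a_\pm^2a_\mp\,\Pi^\pm_f(K,a_\mp t),$$

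where $\Pi_f^\pm$ is the limiting rate for the data $f^\pm$. Therefore

$$\Pi^\pm_{\max}:=\sup_t\Pi_\infty^\pm=C^\pm E^\pm\sqrt{E^\mp}.\tag{6}$$

The constants $C^\pm$ depend only on $K$ and the shapes $f^\pm$. By (b), $C^\pm>0$ if $U^\mp\not\equiv0$ and $f^\pm$ has wave energy below $K$.

If $f^-$ is an $x$-translate of $f^+$, then $C^+=C^-$. When this constant is positive,

$$E^-/E^+=(\Pi^-_{\max}/\Pi^+_{\max})^2$$

at every imbalance. This is the relation tested in [1], here for total energies and peak rates. The two rates evolve on different time scales, so it need not hold at equal times.

**(d) There is no Kolmogorov cascade.** By (5),

$$\mathcal E^\pm(K,t)\le CB_0^{2\eta}(1+t)^2K^{-2}.$$

This excludes both a $k^{-5/3}$ tail and a $k^{-3/2}$ tail.

Now restore a viscosity $\nu$ and a resistivity $\lambda$, keeping the same data. Call the solution $(u_\nu,b_\nu)$, and put $d=\|u_\nu-u\|_2^2+\|b_\nu-b\|_2^2$. Subtracting the equations gives

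$$\dot d+\nu\|\nabla u_\nu\|_2^2+\lambda\|\nabla b_\nu\|_2^2\le C\|\nabla z\|_\infty d+\nu\|\nabla u\|_2^2+\lambda\|\nabla b\|_2^2 .$$

By Gronwall's inequality, at fixed $B_0\ge B_*$ the energy dissipated up to time $B_0^{1-\eta}$ is $O(\nu+\lambda)$. So anomalous dissipation cannot begin on the eddy turnover time, or on any time scale $B_0^\theta$ with $\theta<1$.

## 5. Waves in a Frozen Shear

For $f=\sum_kf_k(y)e^{ikx}$, define

$$[f]_s=\sum_k(1+|k|)^s\|f_k\|_\infty .$$

These are algebra norms, and $P$ is bounded in each of them. Indeed, on a mode $k\ne0$, $P$ is built from the identity, $k^2(k^2-\partial_y^2)^{-1}$ and $k\partial_y(k^2-\partial_y^2)^{-1}$, whose kernels have mass at most one. On $k=0$ it keeps the first component and averages the second.

We need to know that phase mixing does not concentrate the wave energy in thin layers.

**Lemma.** *Let $U$ be constant or have only critical points of finite order. There is an integer $s\ge1$ such that, for smooth solenoidal $f$ and $\tau\ge0$,*

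$$[S_U(\tau)f]_0\le C\log^s(2+\tau)\,[f]_s.\tag{7}$$

*Proof.* Constant $U$ gives a translation, and the mode $k=0$ is stationary. So take $U$ nonconstant and a single mode $e^{ikx}(\varphi',-ik\varphi)$, of initial supremum one. By conjugation we may assume $k\ge1$. In the time $\theta=k\tau$,

$$\partial_\theta\varphi'+iU\varphi'+ip=0,\qquad -i\partial_\theta\varphi+U\varphi+k^{-2}p'=0.\tag{8}$$

Unitarity and the $L^2$ bound for $P$ give $\|k\varphi\|_\infty+\|p\|_\infty\lesssim k$. It remains to bound $\varphi'$.

Fix $\theta$, and set $\gamma=(1+\theta)^{-1}$ and $L=1+\log(1/\gamma)$. Call a quantity *moderate* if it is at most $C(kL)^C$, with $C$ depending only on $U$. We must show that $\|\varphi'(\theta)\|_\infty$ is moderate.

**1. Laplace transform.** For $c=c_r+i\gamma$, let $(\Phi,\hat p)=i\int_0^\infty e^{ict}(\varphi,p)(t)\,dt$ and $a=U-c$. Then

$$a\Phi'+\hat p=\varphi_0',\qquad k^2a\Phi+\hat p'=k^2\varphi_0.\tag{9}$$

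Hence, for periodic $\chi\in H^1$,

$$\mathcal B(\Phi,\chi):=\int a(\Phi'\chi'^*+k^2\Phi\chi^*)=\int(\varphi_0'\chi'^*+k^2\varphi_0\chi^*).$$

For $|c_r|\ge2\|U\|_\infty+1$, this gives $\|\Phi'\|_2+k\|\Phi\|_2\lesssim|c_r|^{-1}$. Since $\hat p$ is the pressure belonging to $\Phi$, we get $\|\hat p\|_\infty\lesssim k/|c_r|$.

Steps 2–4 show that $\|\hat p\|_\infty$ is moderate for the remaining $c_r$. Because $U$ has finitely many monotone branches,

$$\int\frac{|U'|}{|a|}\lesssim L,\qquad\int\frac{\gamma|U'|}{|a|^2}\lesssim1.\tag{10}$$

**2. Coercivity.** Put $Q(\chi)=\int|a|(|\chi'|^2+k^2|\chi|^2)$. We first show

$$|U'(y)|\,|\chi(y)|^2\lesssim L\,Q(\chi).\tag{11}$$

On the middle third of the branch containing $y$, the integral of $|a|$ is bounded below uniformly in $c$. So some point $y_1$ there has $|\chi(y_1)|^2\lesssim Q(\chi)$. Since the critical points have finite order, $|U'|\gtrsim|U'(y)|$ between $y$ and $y_1$. Cauchy–Schwarz and (10) give (11).

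Now suppose $|\mathcal B(\Psi,\chi)|\le\kappa\,Q(\chi)^{1/2}$ for all $\chi$. We claim

$$Q(\Psi)^{1/2}\lesssim L\kappa.\tag{12}$$

Write $Q=Q(\Psi)$. Taking $\chi=\Psi$ and imaginary parts gives $\gamma\int|\Psi'|^2\le\kappa Q^{1/2}$. By (10) and (11),

$$\int\gamma U'^2|\Psi|^2/|a|^2\lesssim LQ.$$

The phase $\mu=a/|a|$ satisfies $|\mu'|=\gamma|U'|/|a|^2$, so $Q(\mu\Psi)\lesssim LQ$. Taking $\chi=\mu\Psi$ yields

$$Q\lesssim\kappa(LQ)^{1/2}+(\kappa Q^{1/2})^{1/2}(LQ)^{1/2},$$

which proves (12).

**3. Critical points.** Let $\rho=c_0/(kL)$, with $c_0$ a small constant. Let $j_0$ be the largest order of vanishing of $U-U(y_0)$ at a critical point $y_0$. If $\gamma\ge\rho^{j_0}$, the trivial bound $\|\hat p\|_\infty\lesssim k/\gamma$ is moderate. So assume $\gamma<\rho^{j_0}$.

On $I=[y_0-\rho,y_0+\rho]$ we claim

$$\int_I\frac1{|a|}\lesssim L\left|\int_I\frac1a\right|,\qquad |a(y)|\left|\int_y^{e(y)}\frac1{|a|}\right|\lesssim L\rho,\tag{13}$$

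where $e(y)$ is the endpoint on the same side of $y_0$ as $y$.

For $y_1$ between $y$ and $e(y)$, we have $|a(y)|\le|a(y_1)|+C\rho|U'(y_1)|$. With (10), this gives the second inequality.

The first is immediate if $U-c_r$ has no zero in $I$, since $1/a$ then stays in one quadrant. Otherwise choose a smooth coordinate with $U-U(y_0)=\pm\xi^j$, and put $d=|c-U(y_0)|^{1/j}$. Then $\gamma\le d^j$ and $d\lesssim\rho$, and the zero lies in $|\xi|\le d$. Using $|a|\gtrsim d^j$ for $|\xi|\le d/2$, and (10) elsewhere, we get $\int_I|a|^{-1}\lesssim Ld^{1-j}$. Next to the zero, $|a|\le2\gamma$ on a subinterval of length $\gtrsim\gamma d^{1-j}$. Hence

$$\operatorname{Im}\int_Ia^{-1}=\int_I\gamma|a|^{-2}\gtrsim d^{1-j},$$

and (13) follows.

For bounded $g$ on $I$, define

$$p_*[g]=\frac{\int_Ig/a}{\int_I1/a},\qquad \Phi[g](y)=\int_{y_0-\rho}^y\frac{g-p_*[g]}a .$$

The function $\Phi[g]$ vanishes at both endpoints. By (13),

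$$|p_*[g]|\lesssim L\|g\|_\infty,\qquad \|a\Phi[g]\|_\infty\lesssim L^2\rho\|g\|_\infty .$$

For small $c_0$, contraction therefore solves

$$g=\varphi_0'-k^2\int_{y_0}^y(\varphi_0-a\Phi[g]),$$

with $\|g\|_\infty\lesssim1$. The pair $\Phi_1=\Phi[g]$, $p_1=p_*[g]+\varphi_0'-g$ solves (9) on $I$, and $\|p_1\|_\infty\lesssim L$.

**4. Gluing.** Do this at every critical point, and extend $\Phi_1$ by zero to the complement $O$ of the intervals. Then $\Psi=\Phi-\Phi_1$ satisfies

$$\mathcal B(\Psi,\chi)=\int_O(\varphi_0'\chi'^*+k^2\varphi_0\chi^*)+\sum_Ip_1\chi^*\big|_{\partial I}.$$

On the closure of $O$ we have $|U'|\gtrsim\rho^{j_0-1}$. So (10) and (11) allow a moderate $\kappa$ in (12). It follows that $\|a\Phi'\|_2+\|a\Phi\|_2$ is moderate. By (9), so is $\|\hat p\|_{H^1}$, and hence $\|\hat p\|_\infty$.

**5. Inversion.** Integrate the first equation of (8) and use Parseval's identity:

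$$|\varphi'(\theta,y)|\le1+\left|\int_0^\theta e^{iU(y)t}p(t,y)\,dt\right|\lesssim1+\int\frac{|\hat p(c,y)|}{|U(y)-c|}\,dc_r .$$

This is moderate. Since $L\lesssim k\log(2+\tau)$, summing over $k$ gives (7). ∎

## 6. MHD in Flux Coordinates

The flux function as a coordinate and the Lagrangian form of MHD are both established tools [13]. We derive the identities that we need.

Put $\varepsilon=1/B_0$. Rescale amplitude and time so that the mean field is $e_1$ and the data are $\varepsilon z_0^\pm$. Write $B=e_1+b=(\psi_y,-\psi_x)$, where $\psi-y$ is periodic, initially of zero mean, and $\psi_t+u\cdot\nabla\psi=0$.

While $B_1>0$, the pair $(x,\psi)$ gives coordinates on the torus, with inverse $y=Y(t,x,\psi)$. From now on, derivatives, norms and $P$ refer to $(t,x,\psi)$. We have

$$Y_\psi=h:=1/B_1,\qquad Y_x=\sigma:=B_2/B_1,\qquad Y_t=u_2-\sigma u_1 .$$

Define

$$M=\begin{pmatrix}h&0\\-\sigma&1\end{pmatrix},\qquad v^\pm=Mz^\pm,\qquad\partial_\pm=\partial_t\pm\partial_x,\qquad D^\pm=\partial_\pm+z_1^\pm\partial_x .$$

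Both Elsässer transport operators annihilate $\psi$, so (1) becomes

$$hM^{-T}D^\mp z^\pm+\nabla p=0,\qquad\nabla\cdot v^\pm=0.\tag{14}$$

Let $\beta=(v^+-v^-)/2=(1-h,\sigma)$. Then $M=I-\beta e_1^T$, so $z^\pm=v^\pm+O(|v|^2)$ is an analytic function of $v=(v^+,v^-)$. Also $Mu=(hu_1,Y_t)$ is solenoidal, which gives $\partial_t\beta=\partial_x(Mu)$. Consequently

$$\partial_\pm\beta=\partial_xv^\pm,\qquad W:=\partial_-v^+=\partial_+v^- .\tag{15}$$

We use three forms of (14).

**Wave form.** Use $M\,dz^\pm=dv^\pm+z_1^\pm d\beta$, and put $G=hM^{-T}M^{-1}$. Then

$$G(W+J)+\nabla p=0,\qquad J=z_1^-\partial_xv^++z_1^+\partial_xv^-+z_1^+z_1^-\partial_x\beta .$$

Since $W$ is solenoidal,

$$W=-P\big((G-I)W+GJ\big).\tag{16}$$

**Transport form.** Let $q^\pm=hM^{-T}z^\pm=(z_1^\pm+\sigma z_2^\pm,\;hz_2^\pm)$. The first component of (14) is

$$D^\mp q_1^\pm=g^\pm:=-p_x+z_2^\pm(\partial_xv_2^\mp+z_1^\mp\partial_x\sigma).\tag{17}$$

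The fields are recovered from $q_1$ and $v_2$ by

$$\sigma=\frac{v_2^+-v_2^-}2,\qquad z_1^\pm=\frac{q_1^\pm-\sigma v_2^\pm}{1+\sigma^2},\qquad z_2^\pm=\frac{v_2^\pm+\sigma q_1^\pm}{1+\sigma^2}.\tag{18}$$

**Conservation form.** By (15), $\partial_\mp h+\partial_x(hz_1^\mp)=0$ and $D^\mp\sigma+\sigma\partial_xz_1^\mp=\partial_xz_2^\mp$. Hence (14) gives

$$\partial_\mp q^\pm+\partial_x(z_1^\mp q^\pm)+\nabla p=(z^\pm\cdot\partial_xz^\mp)e_1 .$$

The function $\Lambda(v)=h\,z^+\cdot z^-$ has gradients

$$\Lambda_\pm:=\frac{\partial\Lambda}{\partial v^\pm}=q^\mp\pm\tfrac12\big(z_1^+q^-+z_1^-q^+-(z^+\cdot z^-)e_1\big).$$

Adding the two equations for $q^\pm$ therefore yields

$$\partial_+\Lambda_++\partial_-\Lambda_-+2\nabla p=0.\tag{19}$$

We have $\Lambda=v^+\cdot v^-+O(|v|^3)$. Moreover, **$\Lambda$ vanishes whenever $v^+$ or $v^-$ does.** This is a null condition.

## 7. Solution up to the Kraichnan Time

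We now prove the theorem. Null conditions, modified energies and normal forms are familiar from the theory of nonlinear waves [14]. Here they are combined with the Lemma, which handles the resonant interaction.

Let $s$ be an exponent in (7) that works for both $U^\pm$. Set

$$\delta=\eta/4,\qquad A=\varepsilon^{1-\delta},\qquad T=\varepsilon^{-2+4\delta},\qquad m=s+2 .$$

Choose $N$ with $N-3\ge2(m+1)/\delta$, and put $n=N-1$. Note that

$$TA^2=\varepsilon^{2\delta},\qquad TA^3=\varepsilon^{1+\delta},\qquad TA^4=\varepsilon^2,\qquad A^3\le\varepsilon^2 .$$

Constants may depend on the data and on $\eta$, but not on $\varepsilon$. Initially $v^\pm=\varepsilon z_0^\pm(x,\psi)+O(\varepsilon^2)$ in every $C^j$.

Work on the maximal initial subinterval of $[0,T]$ on which the solution is smooth, $B_1>1/2$, and

$$[v]_m+\|\partial_x^Nv\|_2\le A.\tag{20}$$

We shall improve (20) and bound $\nabla z$ there.

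**1. Time derivatives.** Let $\partial$ stand for $\partial_t$ or $\partial_x$. Define

$$|||f|||=[f]_0+\sum_{j=1}^n\|\partial^jf\|_{2n/j},$$

summing over all derivatives of each order. By Hölder's inequality this is an algebra norm, up to a constant. The projection $P$ is bounded in it.

Put $\mathcal N=|||v|||+|||\partial v|||$. While $\mathcal N$ is small, (16) gives $|||W|||\lesssim\mathcal N^2$. Since $\partial_tv^\pm=\pm\partial_xv^\pm+W$, each $\partial^{j+1}v$ equals $\pm\partial_x^{j+1}v$ plus terms $\partial^jW$. The Gagliardo–Nirenberg inequality in $x$, integrated over $\psi$, gives

$$\|\partial_x^{j+1}v\|_{2n/j}\lesssim\|\partial_xv\|_\infty^{1-j/n}\|\partial_x^Nv\|_2^{j/n}\lesssim A .$$

Thus $\mathcal N\lesssim A+\mathcal N^2$. The equations give $\mathcal N(0)=O(\varepsilon)$. By continuity, and by (16) again,

$$\mathcal N\lesssim A,\qquad |||W|||+|||\nabla p|||+[W]_{m-1}+[\nabla p]_{m-1}\lesssim A^2.\tag{21}$$

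**2. A quartic energy estimate.** In this step the indices $i,j,l$ take the values $\pm$. Let $H=(H_{ij})$ be the Hessian of $\Lambda$, and put

$$f^j=\partial_+^Nv^j,\qquad\pi_i=\sum_jH_{ij}f^j .$$

By (15) and (21), $\|f^+\|_2\lesssim A$ and $\|f^-\|_2\lesssim A^2$. Applying $\partial_+^N$ to (19) gives

$$\sum_i\partial_i\pi_i+F+2\nabla\partial_+^Np=0,\qquad F=\sum_i\partial_i(\partial_+^N\Lambda_i-\pi_i).$$

We claim $\|F\|_2\lesssim A^3$. The quadratic part of $\Lambda$ contributes nothing to $F$. The cubic part contributes terms

$$\partial_i\big(\partial_+^av^j\;\partial_+^{N-a}v^l\big),\qquad1\le a\le N-1 .$$

By the null condition, $i,j,l$ are not all equal. If $j$ or $l$ is $-$, that factor is a derivative of $W$. Otherwise $i=-$, and $\partial_i$ turns a factor into a derivative of $W$. So every term has the form $\partial^bW\,\partial^{n-b}(\partial v)$, and is $O(A^3)$ in $L^2$.

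The remaining part of $\Lambda$ contributes products of at least two derivatives of $v$, of total order $N+1$. When there are only two, the coefficient is $O(|v|)$. Hölder's inequality and (21) again give $O(A^3)$, which proves the claim.

Now multiply by the solenoidal field $f^+$, integrate, and use $\partial_if^+=\partial_+f^i$. The pressure drops out, leaving

$$\frac d{dt}\int\Big((\pi_++\pi_-)\cdot f^+-\tfrac12Hf\cdot f\Big)=-\int\Big(\tfrac12(\partial_+H)f\cdot f+F\cdot f^+\Big).$$

The integral on the left is $\|f^+\|_2^2+O(A^3)$. The block $H_{++}$ vanishes when $v^-=0$, so

$$|\partial_+H_{++}|\lesssim|v^-||\partial v|+|W|\lesssim A^2 .$$

The other blocks of $\partial_+H$ are $O(A)$ and multiply $f^-$. Hence the right side is $O(A^4)$.

Since $\partial_+=2\partial_x+\partial_-$, we have $f^+=2^N\partial_x^Nv^++O(A^2)$ in $L^2$. The same argument with the signs exchanged treats $v^-$. We obtain

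$$\|\partial_x^Nv\|_2^2\lesssim\varepsilon^2+A^3+TA^4\lesssim\varepsilon^2.\tag{22}$$

**3. A rough pointwise bound.** We use $\partial_\psi v_2=-\partial_xv_1$ and

$$\|f\|_\infty\lesssim\|f\|_2+\|f_x\|_2+\|f_\psi\|_2+\|f_{x\psi}\|_2 .$$

With (21), these give $|\partial_x^jv_2|\lesssim A$ for $j\le N-2$, and $|\partial_x^jp_x|\lesssim A^2$ for $j\le N-3$.

By (14), $D^-z_1^+=D^+z_1^-$. Hence $D^+$ and $D^-$ commute with each other, and so with $X=\frac12(D^+-D^-)=B_1\partial_x$.

Suppose $|X^jq_1^\pm|\le1$ for $j\le N-3$. Induction on $j$, using (18), bounds $\partial_x^jq_1$ and $\partial_x^jz$ by a constant. In (17), both factors of the product vanish when $v_2\equiv0$, so their derivatives up to this order are $O(A)$. Thus

$$D^\mp X^jq_1^\pm=X^jg^\pm=O(A^2).$$

Integration along characteristics gives $|X^jq_1^\pm|\lesssim\varepsilon+TA^2\ll1$. So the supposition persists, and

$$\|\partial_x^{N-3}v\|_\infty\lesssim1.\tag{23}$$

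**4. The shears are frozen.** Average the first components of (19) and of $\partial_t\beta=\partial_x(Mu)$ over $x$. This shows that

$$\overline{q_1^++q_1^-}\quad\text{and}\quad\overline{v_1^+-v_1^-}\quad\text{are independent of }t.\tag{24}$$

These laws express the conservation of circulation along a field line and of area between field lines. Since $q_1=v_1+O(A^2)$,

$$\overline{v_1^\pm}=\varepsilon U^\pm(\psi)+O(A^2).\tag{25}$$

The error does not accumulate in time.

**5. Removal of the nonresonant terms.** Write $\tilde v=v-\bar v$, and let $\partial_x^{-1}$ be the antiderivative of zero mean. By (16),

$$W=-P(v_1^-\partial_xv^++v_1^+\partial_xv^-)+O(A^3)\quad\text{in }[\cdot]_{m-1}.$$

Define the solenoidal fields

$$w^\pm=v^\pm\mp\tfrac12P\big((\partial_x^{-1}\tilde v_1^\mp)\,\partial_xv^\pm+v_1^\pm\tilde v^\mp\big).$$

We have $\partial_\mp v^\pm=W$ and $\partial_\mp\tilde v^\mp=\mp2\partial_x\tilde v^\mp+\tilde W$. So the correction cancels every quadratic term except $P(\overline{v_1^\mp}\,\partial_xv^\pm)$. With (25),

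$$\partial_\mp w^\pm+\varepsilon P(U^\mp\partial_xw^\pm)=O(A^3)\quad\text{in }[\cdot]_{m-2}=[\cdot]_s .$$

Put $\ell=\log^s(1/\varepsilon)$. Duhamel's formula, the Lemma, and $[w-v]_0\lesssim A^2$ give

$$\big[v^\pm-\varepsilon\zeta^\pm(\varepsilon t,x\pm t,\psi)\big]_0\lesssim\ell(A^2+TA^3)\lesssim\ell\varepsilon^{1+\delta},\qquad[v]_0\lesssim\ell\varepsilon.\tag{26}$$

By (23) and (26), $\|v_k\|_\infty\lesssim\min(\ell\varepsilon,|k|^{3-N})$. Summing over $k$,

$$[v]_m\lesssim(\ell\varepsilon)^{1-(m+1)/(N-3)}\le(\ell\varepsilon)^{1-\delta/2}=o(A).$$

Together with (22), this improves (20).

**6. Derivatives across the field.** Let $r^\pm=\partial_\psi q_1^\pm$ and $R=\|r^+\|_\infty+\|r^-\|_\infty$. By (18),

$$\partial_\psi z_1^\pm=r^\pm+O(A^2(1+R)),\qquad\partial_\psi z_2^\pm=O(A(1+R)).$$

Differentiating (17) and using (21) therefore gives

$$D^\mp r^\pm+r^\mp\partial_xq_1^\pm=O(A^2(1+R)).\tag{27}$$

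Differentiating (24) gives $\overline{r^\pm}=O(A(1+R))$. So we may replace $r^\mp$ by $\tilde r^\mp$ in (27).

Equation (27) also implies $\partial_\pm r^\mp=-\partial_x(z_1^\pm r^\mp)+O(A(1+R))$. Hence $\Gamma^\mp=\partial_x^{-1}\tilde r^\mp$ satisfies

$$D^\mp\Gamma^\mp=\mp2\tilde r^\mp+O(A(1+R)).$$

By (17), $D^\mp\partial_xq_1^\pm=O(A^2)$. Combining these,

$$D^\mp\big(r^\pm\mp\tfrac12\Gamma^\mp\partial_xq_1^\pm\big)=O(A^2(1+R)).$$

The correction is $O(AR)$, so $R(t)\lesssim\varepsilon+A^2\int_0^t(1+R)$. Since $A^2T\le1$, we get $R\lesssim\varepsilon+A^2t$. In the Cartesian variables this means

$$|\partial_yz|\lesssim A+A^2t,\qquad|\partial_xz|\lesssim A.\tag{28}$$

**7. Continuation.** A smooth ideal MHD solution can be continued as long as its vorticity and current remain bounded [15]. This holds by (28). Also $B_1=1+O(A)$, and (20) has been improved. So the maximal interval is all of $[0,T]$.

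The mean of $\psi-y$ stays zero, because $u$ has zero mean. Its Cartesian gradient has size $|b|\lesssim\ell\varepsilon$, so $|Y-\psi|\lesssim\ell\varepsilon$. By (28), evaluating $z$ at $y=\psi$ instead of $y=Y$ changes it by $O(\ell\varepsilon^{1+2\delta})$. Since $z-v=O(A^2)$, (26) gives

$$|z^\pm(t,x,y)-\varepsilon\zeta^\pm(\varepsilon t,x\pm t,y)|\lesssim\ell\varepsilon^{1+\delta}.$$

In the original units $T$ becomes $B_0^{1-\eta}$. For large $B_0$, the last bound gives (4), and (28) gives (5). ∎

## 8. Conclusions

We have determined the evolution of decaying two-dimensional MHD in a strong mean field, up to Kraichnan's time apart from an arbitrarily small power of $B_0$.

The result accounts for the kind of cascade rates reported in [1]. In the limit they are independent of $B_0$, they are unequal when the flow is imbalanced, and their peak values obey the Kolmogorov-like law (6) at any imbalance. But they arise from phase mixing by two frozen shears, and the dissipation vanishes with the viscosity and resistivity. A measurement of the flux ratio therefore cannot by itself establish a $k^{-5/3}$ cascade.

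The threshold $B_*$ is not explicit, so we do not claim that it covers the values $B_0\le5$ used in [1]. The theorem does not address times of order $B_0$ and beyond, or forced turbulence. It also does not extend to three dimensions, where the modes with $k_\parallel=0$ interact among themselves.
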